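\documentclass[11pt,reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{construction}[thm]{Construction}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\et}{\textnormal{\'et}}

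\title{A geometric Jacquet--Langlands correspondence for the mod $p$ cohomology of Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Abstract}
Consider a compact Shimura variety of Hodge type, with hyperspecial level at an odd prime $p$. Let $J$ be the group of self-quasi-isogenies of a basic point, and let $\cA$ be the smooth representation of $J$ on the automorphic forms modulo $p^m$ of the definite inner form. We prove that the cohomology modulo $p^m$ of any automorphic vector bundle, in all degrees, is computed by $\Hom_J(\Pi_\bullet,\cA)$. Here $\Pi_\bullet$ is a complex of finitely presented representations built from the Rapoport--Zink space. We also construct a local functor which carries $\cA$ to the mod $p$ \'etale cohomology of the generic fiber, with its local Galois action. Both results assume an isotropy condition on $J$. This condition can fail only in inner type $A$, and it is necessary when the adjoint group is simple over $\Q_p$.

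\tableofcontents

\section{Introduction}

\subsection{Overview}

There are two standard notions of a mod $p$ automorphic form. A geometric form is a coherent cohomology class on the special fiber of a Shimura variety. An algebraic form is a function on the adelic quotient of an inner form which is compact at infinity. Geometric forms exist in irregular weights, and their theory depends on positivity and vanishing theorems. Algebraic forms assemble into a single smooth representation of a $p$-adic group, and this representation is the object studied in the mod $p$ Langlands program. The comparison of the two notions is the subject of the conjectures of Diamond and Sasaki \cite{DS} for $GL_2$. Extending it to higher rank is one of the motivations for Yang's ampleness criterion \cite{Y2}.

In this paper we show that the representation on the algebraic side determines the whole of the geometric side, through a construction which is local at $p$. The mechanism is already visible on a surface.

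\medskip\noindent\textbf{Example:} Let $X$ be the special fiber of a compact $U(2)$-Shimura surface over a real quadratic field in which $p$ is inert, in the setting of \cite{Y2}. Let $\mathcal L=\omega_1^{k_1}\otimes\omega_2^{k_2}$, with $0\le k_1,k_2\le p-2$. The supersingular locus $Z$ is a normal crossing divisor of weight $(p-1,p-1)$. Its components are projective lines, on which $\mathcal L$ has degree $pk_1-k_2$ or $pk_2-k_1$ (see \cite{Hel,TX}). By \cite{Y1}, the bundle $\cO(Z)\otimes\mathcal L^{-1}$ is ample. Kodaira vanishing \cite{DI} therefore gives
\[
H^0(X,\mathcal L)=H^0(Z,\mathcal L).
\]
The components and the nodes of $Z$ are indexed by Shimura sets of a definite unitary group. So the right hand side is the kernel of an operator at $p$ between two spaces of algebraic automorphic forms. This description includes the weights in which some $k_i$ equals one.

\medskip\noindent\textbf{Question:} Can the cohomology of a Shimura variety, in every weight and every degree, be extracted from algebraic automorphic forms by a local operation at $p$?

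\medskip
The closest earlier results that we know of are the following.
\begin{enumerate}
\item Serre \cite{Ser}, Ghitza \cite{Ghi} and Terakado--Yu \cite{TY} restrict forms to the zero dimensional stratum. They show that the same Hecke eigensystems occur on both sides when all weights are taken together.
\item Emerton--Reduzzi--Xiao \cite{ERX}, Boxer \cite{Box} and Goldring--Koskivirta \cite{GK} use Hasse invariants to move eigensystems from higher cohomology to degree zero. The weight changes in the process.
\item The geometric Jacquet--Langlands correspondences of \cite{Hel,TX,XZ,Y2} relate strata and cycles on Shimura varieties for different inner forms. Ortiz \cite{Ort} studies a conjectural comparison between de Rham and \'etale Serre weights.
\item Scholze \cite{Sch} constructs a functor from mod $p$ representations of $GL_n$ over a $p$-adic field to Galois representations. Its link with global cohomology comes from a prime of bad reduction, where the entire Shimura variety is $p$-adically uniformized.
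\end{enumerate}
At a prime of good reduction only the basic locus is uniformized, and it may have large codimension. We show that it nevertheless gives a positive answer to the question.

\subsection{Statement of the main results.}

Let $(G,\mathscr D)$ be a Shimura datum of Hodge type with Hodge cocharacter $\mu$. We assume that its Shimura varieties are compact, of dimension $d\ge1$. Let $p$ be an odd prime and let $K_p\subseteq G(\Q_p)$ be hyperspecial. Put $k=\overline\F_p$, $W=W(k)$ and $\Lambda=W/p^m$. We fix a sufficiently small neat level $K_0\subseteq G(\Af^p)$, and $K$ always denotes an open subgroup of $K_0$. Let $S_K$ and $X_K$ be the base changes to $\Lambda$ and to $k$ of the canonical integral model of $Sh_K:=Sh_{K_pK}(G,\mathscr D)$.

The basic locus determines an inner form $G'$ of $G$, which is compact modulo center at infinity and satisfies $G'(\Af^p)=G(\Af^p)$. We set $J=G'(\Q_p)$ and
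\[
\cA(K,R)=C^\infty\big(G'(\Q)\backslash G'(\Af)/K,\ R\big)
\]
for a ring $R$. This is a smooth representation of $J$ with a commuting action of the prime-to-$p$ Hecke operators. By the \emph{local datum} we mean the basic Rapoport--Zink space $\M$, with the structures listed in Theorem \ref{uniformization}(1). Our hypothesis is:
\begin{equation}\tag{I}\label{iso}
\text{every $\Q_p$-simple factor of $J^{\rm ad}$ on which $\mu$ is nontrivial is isotropic.}
\end{equation}
Anisotropic simple $p$-adic groups are of inner type $A$. Hence \eqref{iso} is automatic if $G^{\rm ad}_{\Q_p}$ has no factor of the form ${\rm Res}\,PGL_n$. For the unitary varieties of \cite{Y2}, of signature $(m_i,n-m_i)_i$, it says that $\gcd(n,\sum_i m_i)>1$.

A smooth representation of $J$ over $\Lambda$ is \emph{finitely presented} if it is the cokernel of a map between two finite sums of compact inductions of finite length representations of compact open subgroups.

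\begin{thm}\label{A}
Assume \eqref{iso}. Let $\cV$ be any automorphic vector bundle over $\Lambda$. There is a complex $\Pi_d\to\cdots\to\Pi_0$ of finitely presented smooth representations of $J$ over $\Lambda$ such that, for all $K$, there is a Hecke equivariant quasi-isomorphism
\[
R\Gamma(S_K,\cV)\simeq\Hom_J\big(\Pi_\bullet,\cA(K,\Lambda)\big).
\]
The complex is constructed from the local datum, the weight, and finitely many sufficiently large integers. For finitely many Shimura data with the same local datum, a single complex can be used.
\end{thm}

Let $E$ be the completion of the reflex field at the chosen place above $p$, and let $W_E$ be its Weil group.

\begin{thm}\label{B}
Assume \eqref{iso}. For each $i$ there is an additive functor $\mathbb S^i$ from smooth representations of $J$ over $\F_p$ to $\F_p[W_E]$-modules, constructed from the local datum alone, with Hecke and $W_E$-equivariant isomorphisms
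\[
H^i_{\et}(Sh_{K,\overline E},\F_p)\simeq\mathbb S^i\big(\cA(K,\F_p)\big)\qquad\text{for all }K.
\]
\end{thm}

\begin{thm}\label{C}
If $J$ is compact modulo its center, then the conclusions of Theorems \ref{A} and \ref{B} are false, already for $H^0$ with trivial coefficients. In particular, \eqref{iso} is necessary and sufficient when $G^{\rm ad}_{\Q_p}$ is simple.
\end{thm}

No regularity, smallness or genericity condition is imposed on the weight or on the Hecke eigenvalues.

\subsection{Applications.}

Let $\mathfrak m$ be a maximal ideal of the spherical Hecke algebra over $\F_p$, taken away from $p$ and the level.

\subsubsection{Weights of mod $p$ automorphic forms.}

Put $\pi(\mathfrak m)=\cA(K,k)[\mathfrak m]$. Algebraic modularity of $\mathfrak m$ in a Serre weight $\sigma$ means that the compact induction of $\sigma$ has a nonzero map to $\pi(\mathfrak m)$. Geometric modularity turns out to be a condition of the same shape.

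\begin{coro}
Assume \eqref{iso}. For every automorphic vector bundle $\cV$ over $k$ there is a finitely presented representation $\Pi_{\cV}$ of $J$ such that, for all $K$ and $\mathfrak m$,
\[
H^0(X_K,\cV)[\mathfrak m]\simeq\Hom_J\big(\Pi_{\cV},\pi(\mathfrak m)\big).
\]
\end{coro}
\begin{proof}
Take the cokernel of $\Pi_1\to\Pi_0$ in Theorem \ref{A}.
\end{proof}

\subsubsection{Local Galois representations.}

\begin{coro}\label{det}
Assume \eqref{iso}. Consider two Shimura data with the same local datum, and use subscripts $1,2$ for the attached objects. Suppose that $\cA_1(K_1,\F_p)_{\mathfrak m_1}$ and $\cA_2(K_2,\F_p)_{\mathfrak m_2}$ are isomorphic as abstract representations of $J$. Then, for all $i$,
\[
H^i_{\et}(Sh_{1,\overline E},\F_p)_{\mathfrak m_1}\simeq H^i_{\et}(Sh_{2,\overline E},\F_p)_{\mathfrak m_2}
\]
as representations of ${\rm Gal}(\overline E/E)$. Moreover $H^i(X_1,\cV)_{\mathfrak m_1}\simeq H^i(X_2,\cV)_{\mathfrak m_2}$ for all $i$ and all weights.
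\end{coro}
\begin{proof}
The invariants of $\cA=\cA(K,\F_p)$ under an open pro-$p$ subgroup are finite, and they meet every nonzero subrepresentation. Hence $\cA$ is the finite direct sum of its localizations. Let $\mathbb G$ be one of the additive functors given by Theorems \ref{A} and \ref{B}. A Hecke operator outside $\mathfrak m$ is invertible on $\cA_{\mathfrak m}$, and so on the finite dimensional space $\mathbb G(\cA_{\mathfrak m})$. It follows that $\mathbb G(\cA_{\mathfrak m})=\mathbb G(\cA)_{\mathfrak m}$. Finally, $W_E$ is dense in the Galois group.
\end{proof}

\begin{rmk}
We do not show that our functors turn short exact sequences of representations into long exact sequences, as Scholze's do. For this reason Corollary \ref{det} uses the generalized eigenspace, and we do not prove that $\pi(\mathfrak m)$ alone suffices. Noncompact varieties and deeper level at $p$ are not treated.
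\end{rmk}

\subsection{Ingredients of the proof.}

\subsubsection{Strata Hasse invariants and ampleness.}

Following \cite{ERX,Box,GK}, we resolve a vector bundle by very positive sheaves on thickened Ekedahl--Oort strata. This expresses its cohomology through global sections. We then use Hasse invariants a second time, to cut each stratum down to a thickened curve. The Enriques--Severi--Zariski argument, as in Grothendieck's Lefschetz theory \cite{SGA2}, shows that the global sections do not change. Under \eqref{iso} all of these curves lie in the basic locus, where sections are described by uniformization.

\subsubsection{Prismatic cohomology.}

To reach \'etale cohomology, we represent the prismatic cohomology of Bhatt--Scholze \cite{BS} by a complex which involves no choice of coordinates, so that $J$ acts on it. The terms are rings of functions on arithmetic jet spaces in the sense of Buium \cite{Bui}, and the presentation is suggested by the prismatization of \cite{BL}. We show that they are unions of $J$-equivariant vector bundles. The limit of the Hasse resolutions is a Cousin complex, of the kind used in \cite{BP}, and it handles all these bundles at once.

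\subsubsection{Structure of the paper.}

Sections 2 and 3 recall the uniformization and the stratification, and show that the one dimensional strata are basic. Section 4 converts sections on thickened strata into homomorphisms of representations. Theorem \ref{C} is proved in Section 5. Section 6 constructs the prismatic complex, and Section 7 proves Theorems \ref{A} and \ref{B}.

\section{Shimura varieties of Hodge type}

\subsection{Notations.}

Let $\mathscr S_K$ be the base change to $W$ of the canonical integral model. It is smooth \cite{Kis} and projective, with ample Hodge line bundle $\omega$ \cite{MP}. The maps $\mathscr S_K\to\mathscr S_{K_0}$ are finite \'etale. The de Rham cohomology of the universal abelian scheme, with its tensors and its Hodge filtration, defines a torsor under a parabolic subgroup $P$. An \emph{automorphic vector bundle} over $\Lambda$ is the bundle attached to an algebraic representation of $P$ on a finite free $\Lambda$-module.

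We omit pullbacks from the notation. The absolute Frobenius is denoted by $F$. For a $\Lambda$-module $M$ we put $M^\vee=\Hom_\Lambda(M,\Lambda)$. This functor is exact and faithful, and it is a duality on modules of finite length.

\subsection{Uniformization of the basic locus.}

Let $\mathbb X$ be the $p$-divisible group at a basic point.

\begin{thm}[\cite{RZ,Kim,HP}]\label{uniformization}
\begin{enumerate}
\item There is a closed formal subscheme $\M$ of the Rapoport--Zink space of $\mathbb X$ over $W$, on which the universal $p$-divisible group carries crystalline tensors. It has commuting actions of $J$ and of a Weil descent datum over $E$, and both lift to the $p$-divisible group with its tensors. The irreducible components of $\M_{\rm red}$ are projective.
\item The completion of $\mathscr S_K$ along the basic locus is isomorphic to
\[
G'(\Q)\backslash\ \M\times G(\Af^p)/K,
\]
and the quotient map is \'etale. The isomorphism respects the Hecke action, the descent data, and the $p$-divisible groups with their tensors.
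\end{enumerate}
\end{thm}

In particular, the $P$-torsor pulls back to a $J$-equivariant torsor on $\M$.

\begin{lem}\label{smooth}
Let $D\subseteq\M$ be a quasi-compact subscheme.
\begin{enumerate}
\item Some open subgroup of $J$ acts trivially on $D$ and on the $P$-torsor over $D$.
\item The set of $g\in J$ with $gD\cap D\ne\emptyset$ is relatively compact.
\end{enumerate}
\end{lem}
\begin{proof}
Let $(\mathcal G,\varrho)$ be the universal $p$-divisible group and quasi-isogeny over $D$, and suppose $p^r\cO_D=0$. By rigidity of quasi-isogenies, there is $t$ such that $p^t\varrho u\varrho^{-1}$ lifts to an endomorphism of $\mathcal G$ for all $u\in\End(\mathbb X)$. If $g\in J\cap(1+p^{t+r}\End(\mathbb X))$, then $\varrho g\varrho^{-1}$ lifts to an automorphism of $\mathcal G$ congruent to $1$ modulo $p^r$. This gives (1). For (2), the denominators of $\varrho^{\pm1}$ are bounded on $D$. So the denominators of $g^{\pm1}$ are bounded when $gD$ meets $D$.
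\end{proof}

\begin{definition}
A \emph{local sheaf} is a $G(\Af^p)$-equivariant coherent sheaf $\cE$ on the tower $(S_K)_K$, together with a $J$-equivariant coherent sheaf on $\M\otimes\Lambda$, also written $\cE$, and a $G'(\Q)\times G(\Af^p)$-equivariant identification of their pullbacks to $\M\times G(\Af^p)$. We require that, for each quasi-compact closed subscheme $D\subseteq\M\otimes\Lambda$, an open subgroup of $J$ acts trivially on $\cE|_D$.
\end{definition}

Local morphisms, local sections and local closed subschemes are defined in the same way. Automorphic vector bundles are local, by Lemma \ref{smooth}.

\section{$G$-zips and the Ekedahl--Oort stratification}

\subsection{Hasse invariants.}

Let $\cZ$ be the stack of $G$-zips of type $\mu$. Let $\cZ^{(j)}$ be the reduced closed substack formed by the strata of codimension at least $j$.

\begin{thm}[{\cite{Zha}, \cite[Sections 4 and 5]{GK}}]\label{hasse}
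There are smooth morphisms $\zeta:X_K\to\cZ$, compatible with the prime-to-$p$ Hecke action, and $\omega$ is the pullback of a line bundle on $\cZ$. There are an integer $c\ge1$ and sections $h_j\in H^0(\cZ^{(j)},\omega^c)$, for $0\le j<d$, such that the zero set of $h_j$ is $\cZ^{(j+1)}$.
\end{thm}

After taking norms, we may assume that the $h_j$ are defined over the residue field of $E$. Put $X_K^{(j)}=\zeta^{-1}(\cZ^{(j)})$; it has codimension at least $j$. The $G$-zip is determined by the $p$-divisible group with its tensors. Hence $\zeta$ induces a $J$-invariant map on $\M\otimes k$, and the subschemes $X^{(j)}$ and the sections $h_j$ are local.

\subsection{Strata of dimension one.}

\begin{prop}\label{basic}
If \eqref{iso} holds, then $X_K^{(d-1)}$ is contained in the basic locus.
\end{prop}
\begin{proof}
Let $x$ be a closed point of $X_K^{(d-1)}$, with $\sigma$-conjugacy class $[b]$ and dominant Newton point $\nu$. The central leaf through $x$ lies in the Ekedahl--Oort stratum of $x$, and has dimension $\langle2\rho,\nu\rangle$ by \cite{Ham}. Here $2\rho$ is the sum of the positive roots. This integer is therefore $0$ or $1$, and it is $0$ exactly when $x$ is basic. Suppose that it is $1$.

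By \cite{He}, the class $[b]$ is represented by a $\sigma$-straight element $w$ of the Iwahori--Weyl group. This means that $w\sigma(w)\cdots\sigma^{r-1}(w)$ has length $r\langle2\rho,\nu\rangle=r$ for all $r\ge1$. Write $w=s\tau$, with $s$ a simple affine reflection and $\tau$ of length zero. Then $\tau$ represents the basic class, and $\theta={\rm Ad}(\tau)\circ\sigma$ is the action of the Frobenius of $J$ on the affine Dynkin diagram.

The products $s\,\theta(s)\cdots\theta^{r-1}(s)$ have length $r$, so the $\theta$-orbit of $s$ generates an infinite group. This orbit must therefore contain a connected component of the diagram. It is then the whole diagram of one $\Q_p$-simple factor. The rank of that factor of $J^{\rm ad}$ is the number of $\theta$-orbits minus one \cite{Tit}, which is zero. On the other hand, $\nu$ is nontrivial on this factor, and so is $\mu$, by Mazur's inequality. This contradicts \eqref{iso}.
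\end{proof}

\section{Calculus on thickened strata}

Throughout this section we assume \eqref{iso}. Let $\widehat S_K$ be the completion of $S_K$ along $X_K^{(d-1)}$, and let $\widehat\M$ be the corresponding completion of $\M\otimes\Lambda$. Theorem \ref{uniformization} and Proposition \ref{basic} give
\begin{equation}\label{curveunif}
\widehat S_K=G'(\Q)\backslash\ \widehat\M\times G(\Af^p)/K.
\end{equation}

\subsection{Hasse resolutions.}

\begin{lem}\label{power}
Let $\mathfrak a$ be an ideal of a ring, with $p\in\mathfrak a$ and $\mathfrak a^r=0$. If $x\equiv y\pmod{\mathfrak a}$, then $x^{p^e}=y^{p^e}$ for $e\ge r$.
\end{lem}
\begin{proof}
For $i\ge1$, a congruence modulo $\mathfrak a^i$ gives a congruence of $p$-th powers modulo $\mathfrak a^{i+1}$.
\end{proof}

\begin{definition}
A \emph{thickening of codimension $j$} is a local closed subscheme $Y\supseteq X^{(j)}$ with the same support as $X^{(j)}$, such that each $Y_K$ is flat over $\Lambda$ and has Cohen--Macaulay special fiber of pure codimension $j$.
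\end{definition}

\begin{construction}\label{cut}
Let $Y$ be a thickening of codimension $j<d$. The ideal of $X^{(j)}$ in $Y$ is nilpotent and contains $p$. By Lemma \ref{power}, for large $e$ the $p^e$-th powers of Zariski local lifts of $h_j$ glue to a section $s$ of $\omega^{cp^e}$ on $Y$. This applies both on $S_K$ and on $\M$. The result does not depend on the lifts, so it is equivariant and $s$ is a local section.

The zero set of $s$ has codimension at least $j+1$. Thus $s$ is a nonzerodivisor on the Cohen--Macaulay special fiber of $Y_K$. By flatness it is a nonzerodivisor on $Y_K$, and its zero scheme is a thickening of codimension $j+1$.
\end{construction}

Starting from $Y_0=S$, we obtain thickenings $Y_0\supseteq Y_1\supseteq\cdots\supseteq Y_d$, where $Y_{j+1}$ is cut out by $s_j\in H^0(Y_j,\omega^{a_j})$. Once $Y_j$ is fixed, $a_j$ can be taken arbitrarily large. Put $s_d=1$, $a_d=0$ and
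\[
\cR^j=\omega^{a_0+\cdots+a_j}|_{Y_j}.
\]
Splicing the short exact sequences of the divisors $Y_{j+1}\subseteq Y_j$, we get an exact sequence of local sheaves
\begin{equation}\label{res}
0\longrightarrow\cO\xrightarrow{\ s_0\ }\cR^0\xrightarrow{\ s_1\ }\cR^1\longrightarrow\cdots\xrightarrow{\ s_d\ }\cR^d\longrightarrow0.
\end{equation}
The arrow labelled $s_j$ is restriction to $Y_j$ followed by multiplication by $s_j$. We call $\cR^\bullet$ a \emph{Hasse resolution}.

\subsection{Vanishing in \'etale towers.}

The bounds in Serre vanishing must be made independent of $K$. The usual Frobenius argument for Kodaira vanishing achieves this.

\begin{lem}\label{vanish}
Let $Y$ be a thickening of codimension $j$, and let $\cE$ be a vector bundle on $S_{K_0}$. There is an integer $a^*$ such that, for all $a\ge a^*$ and all $K$,
\[
H^i(Y_K,\cE\otimes\omega^a)=0\quad(i>0),\qquad H^i(Y_K,\cE\otimes\omega^{-a})=0\quad(i<d-j).
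\]
\end{lem}
\begin{proof}
By flatness we may assume $\Lambda=k$. We first take $j=0$, and prove the second assertion for all bundles $\cE$ by induction on $i<d$. There is nothing to prove for $i=-1$.

The sheaf $\mathcal B=F_*\cO/\cO$ is a vector bundle, and it commutes with \'etale pullback. There is an exact sequence
\[
H^{i-1}(X_K,\mathcal B\otimes\omega^{-a})\longrightarrow H^i(X_K,\omega^{-a})\longrightarrow H^i(X_K,\omega^{-pa}).
\]
By induction the first group vanishes once $a$ exceeds a positive bound independent of $K$. For such $a$, the middle group embeds in $H^i(X_K,\omega^{-p^ta})$ for every $t$. For fixed $K$ this is zero when $t$ is large, by Serre duality and Serre vanishing. This settles $\cE=\cO$. In general, choose an exact sequence of bundles $0\to\cE\to(\omega^b)^{\oplus r}\to\cE'\to0$ on $X_{K_0}$, and apply the induction hypothesis to $\cE'$.

The first assertion for $j=0$ follows by Serre duality, since the canonical bundle commutes with \'etale pullback. For general $j$, the Cohen--Macaulay sheaf $\cE|_Y$ has a resolution of length $j$ by vector bundles on $X_{K_0}$. Both assertions now follow from the case $j=0$.
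\end{proof}

\begin{prop}\label{lef}
Let $Y$ be a thickening of codimension $j\le d-1$, and let $\cE$ be a vector bundle on $S_{K_0}$. Let $C'\subseteq Y_{K_0}$ be a closed subscheme supported in $X_{K_0}^{(d-1)}$. There is a thickening $C\subseteq Y$ of codimension $d-1$, containing $C'$, such that
\[
H^0(Y_K,\cE)\xrightarrow{\ \sim\ }H^0(C_K,\cE)\qquad\text{for all }K.
\]
Consequently, for a thickening $Y$ of any codimension,
\begin{equation}\label{formal}
H^0(Y_K,\cE)=H^0(\widehat S_K,\cE|_Y).
\end{equation}
\end{prop}
\begin{proof}
If $j=d-1$, take $C=Y$. If $j\le d-2$, apply Construction \ref{cut} with $e$ large, and call the resulting thickening $Y'$. Lifts of $h_j$ are nilpotent on $C'$, so $C'\subseteq Y'$. The kernel of $\cE|_Y\to\cE|_{Y'}$ is $\cE\otimes\omega^{-cp^e}|_Y$. Since $d-j\ge2$, Lemma \ref{vanish} shows that this kernel has no $H^0$ and no $H^1$, at any level. We conclude by applying the statement to $Y'$.

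The curves $C$ so obtained are cofinal among the closed subschemes of $Y$ supported in $X^{(d-1)}$. This proves \eqref{formal} for $j\le d-1$, and for $j=d$ it is trivial.
\end{proof}

\subsection{From sheaves to representations.}

For a local sheaf $\cE$ we define
\[
\Pi(\cE)=\varinjlim_D H^0(D,\cE|_D)^\vee,
\]
where $D$ runs over the closed subschemes of $\widehat\M$ which are proper over $\Lambda$. This is a smooth representation of $J$, contravariant in $\cE$.

\begin{prop}\label{rep}
\begin{enumerate}
\item There is a Hecke equivariant isomorphism, functorial in $\cE$,
\[
H^0(\widehat S_K,\cE)\simeq\Hom_J\big(\Pi(\cE),\cA(K,\Lambda)\big).
\]
\item If $\cE$ is locally free on a thickening $C$ of codimension $d-1$ or $d$, then $\Pi(\cE)$ is finitely presented.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Let $U$ be a quasi-compact open subset of a closed subscheme of $\widehat\M$. Its schematic closure $\overline U$ is supported in finitely many components of $\M_{\rm red}$, so it is proper. Compatible sections over all the $D$ therefore glue, and
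\[
\Pi(\cE)^\vee=\varprojlim_D H^0(D,\cE|_D)=H^0(\widehat\M,\cE).
\]
By \eqref{curveunif}, a section on $\widehat S_K$ is a function $f:G(\Af^p)/K\to\Pi(\cE)^\vee$ with $f(\gamma g)=\gamma f(g)$ for $\gamma\in G'(\Q)$. Define
\begin{equation}\label{pair}
\phi_f(v)(g_p,g)=\langle g_p^{-1}f(g),v\rangle,\qquad v\in\Pi(\cE),\quad g_p\in J.
\end{equation}
The function $\phi_f(v)$ is left $G'(\Q)$-invariant. It is locally constant because $v$ is a smooth vector. The map $\phi_f$ is $J$-equivariant, and evaluation at $g_p=1$ is inverse to $f\mapsto\phi_f$. The Hecke operators act through the variable $g$ on both sides.

(2) Let $\widetilde C\subseteq\widehat\M$ be the scheme which uniformizes $C$. Since $C_K$ is quasi-compact, there is a quasi-compact open $U\subseteq\widetilde C$ whose $J$-translates cover $\widetilde C$. Choose a compact open subgroup $J_0$ which acts trivially on $\overline U$. Put
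\[
P_0=\bigoplus_{g\in J/J_0}H^0(\overline{gU},\cE)^\vee,\qquad P_1=\bigoplus_{g,g'\in J/J_0}H^0(\overline{gU\cap g'U},\cE)^\vee.
\]
By Lemma \ref{smooth}(2), the pairs with nonempty intersection form finitely many $J$-orbits. Hence $P_0$ and $P_1$ are finite sums of compact inductions of finite length representations.

The restriction maps and their differences give a complex $P_1\to P_0\to\Pi(\cE)\to0$. Its dual is
\[
0\longrightarrow H^0(\widetilde C,\cE)\longrightarrow\prod_g H^0(\overline{gU},\cE)\longrightarrow\prod_{g,g'}H^0(\overline{gU\cap g'U},\cE).
\]
This is exact. Indeed, a compatible family glues over the open cover $(gU)_g$. The glued section has the prescribed restriction to $\overline{gU}$, because $gU$ is schematically dense there and $\cE$ is locally free. As duality is exact and faithful, the original complex is exact.
\end{proof}

\section{Proof of the main theorems: The necessity part}

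\begin{proof}[Proof of Theorem \ref{C}]
Let $Z_G$ be the common center of $G$ and $G'$. For $g\in G(\Af^p)$, the image of $G'(\Q)\cap gKg^{-1}$ in $G'^{\rm ad}(\Q)$ is bounded at every place. So it is finite, and by neatness it is trivial. As a $J$-space, $G'(\Q)\backslash G'(\Af)/K$ is therefore a finite disjoint union of copies of $(Z_G(\Q)\cap K)\backslash J$. If $K$ contains $Z_G(\Af^p)\cap K_0$, it follows that
\[
\cA(K,R)\simeq\cA(K_0,R)^{\oplus[K_0:K]}.
\]
Suppose that an additive functor computes $H^0(X_K,\cO)$ or $H^0_{\et}(Sh_{K,\overline E},\F_p)$ from these representations. Both groups count the geometric connected components of $Sh_K$. Hence the covering $Sh_K\to Sh_{K_0}$, which has degree $[K_0:K]$, is totally split for all such $K$.

Since $d>0$, the arithmetic group $G(\Q)_+\cap K_pK_0$ contains a noncentral element $\gamma$. Choose a normal open subgroup $K\subseteq K_0$ which contains $Z_G(\Af^p)\cap K_0$ and does not contain $\gamma$. Then $\gamma$ has nontrivial monodromy in this covering, which is a contradiction.
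\end{proof}

\section{A canonical prismatic complex}

In this section $\Lambda=k$. Let $\cO^\flat$ be the tilt of $\cO_{\mathbb C_p}$. Put $A=W(\cO^\flat)$, let $\xi$ generate the kernel of $A\to\cO_{\mathbb C_p}$, and put $A_n=A/(p,\xi^n)$. For an $A_n$-algebra $T$, the ring $W(T)$ is an $A$-algebra by functoriality.

\subsection{Definitions.}

For an $A$-algebra $B$, write $B[\epsilon]$ for the ring $B\oplus B\epsilon$ with $\epsilon^2=\xi\epsilon$. For a $W$-algebra $R$, let $\mathbf P^q_R(B)$ be the set of tuples $(x_0,D_1,\dots,D_q)$ of maps $R\to B$ such that
\[
x_0:R\to B\qquad\text{and}\qquad x_0+\epsilon D_i:R\to B[\epsilon]\quad(1\le i\le q)
\]
are $W$-algebra homomorphisms. Put $D_0=0$ and $x_i=x_0+\xi D_i$. If $\xi$ is a nonzerodivisor in $B$, such a tuple amounts to homomorphisms $x_0,\dots,x_q$ which agree modulo $\xi$. The sets $\mathbf P^\bullet_R(B)$ form a simplicial set: a map of indices $\alpha$ acts by passing to $x_{\alpha(0)}$ and the differences $D_{\alpha(i)}-D_{\alpha(0)}$. A change of the generator $\xi$ only rescales the $D_i$.

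\begin{definition}
Let $Q^q_n(R)$ be the $A_n$-algebra which represents the functor $T\mapsto\mathbf P^q_R(W(T))$.
\end{definition}

It is generated by the Witt components of the universal elements $x_0(f)$ and $D_i(f)$, for $f\in R$. The zeroth component of $x_0$ makes it an $R/p$-algebra.

By a \emph{structure map} we mean a cosimplicial operator, a reduction map $Q^q_{n+1}\to Q^q_n$, multiplication by an element of $\cO^\flat$, or the $p$-th power map $\varphi$. The zeroth components of the $x_i$ agree modulo $\xi$. So, for $p^a\ge n$, each structure map $\alpha$ satisfies
\begin{equation}\label{semi}
\alpha(f^{p^a}y)=f^{p^b}\alpha(y)\qquad(f\in R/p),
\end{equation}
where $b=a+1$ for $\varphi$, and $b=a$ in the other cases.

A \emph{chart} is an \'etale algebra over $R_0=W[t_1,\dots,t_d]$, or the completion of such an algebra along an ideal containing $p$. Both $\mathscr S_K$ and $\M$ are covered by charts. For a chart $R$, the map $R_0/p^r\to R/p^r$ is flat, and relatively perfect modulo $p$. It is therefore formally \'etale.

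\begin{lem}\label{bc}
For a chart $R$, we have $Q^q_n(R)=Q^q_n(R_0)\otimes_{R_0}R$.
\end{lem}
\begin{proof}
Let $T$ be an $A_n$-algebra. The kernel of $W_\ell(T)\to T$ contains $p$ and $\xi^n$, and its $\ell$-th power is zero. Also $\epsilon^{r+1}=\xi^r\epsilon$. Thus
\begin{equation}\label{nil}
\ker\big(W_\ell(T)[\epsilon]\to T\big)\ \text{ is nilpotent, of order bounded in terms of $\ell$ and $n$.}
\end{equation}
Suppose we are given a point of $\mathbf P^q_{R_0}(W(T))$ and an extension of $R_0\to T$ to $R$. By formal \'etaleness, first $x_0$ and then each $x_0+\epsilon D_i$ extends uniquely to $R$, at every length $\ell$. This is the asserted base change.
\end{proof}

We obtain a cosimplicial sheaf $\cQ_n^\bullet$ on the \'etale site of $X_K$, whose terms are quasi-coherent. We regard it as a complex. The group $W_E$ acts on it by transport of structure.

\begin{prop}\label{prism}
There is a Hecke and $W_E$-equivariant isomorphism
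\[
H^i_{\et}(Sh_{K,\overline E},\F_p)\simeq\Big(H^i\big(R\varprojlim_n R\Gamma(X_K,\cQ_n^\bullet)\big)[1/\xi]\Big)^{\varphi=1}.
\]
\end{prop}
\begin{proof}
Let $R$ be \'etale over $R_0$. Let $P^q$ be the $A$-algebra representing $\mathbf P^q_R$, and let $B^q$ be the $(p,\xi)$-completion of the free $\delta$-$A$-algebra on $P^q$. For $R=R_0$, the ring $P^q$ is a polynomial ring and $B^q$ is a completed polynomial ring. In general $B^q$ is completely \'etale over the latter, since $\delta$-structures extend uniquely along such maps \cite[Lemma 2.18]{BS}. So $B^q$ is completely flat over $A$, and $(B^q,\xi B^q)$ is a bounded prism. Through $x_0$ it is an object of the prismatic site of $R\widehat\otimes\cO_{\mathbb C_p}$ over $A$.

For an object $B$ of this site, a morphism $B^q\to B$ is a $(q+1)$-tuple of lifts $R\to B$ of the given map $R\to B/\xi$. Lifts exist because $R$ is smooth. Hence $B^0$ covers the final object, and $B^\bullet$ is its \v{C}ech nerve. The structure sheaf has no higher cohomology on a bounded prism \cite[Corollary 3.12]{BS}, so $B^\bullet$ computes prismatic cohomology.

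The Witt vector functor is right adjoint to the forgetful functor from $\delta$-rings to rings. This gives $B^q/(p,\xi^n)=Q^q_n(R)$. By flatness, $R\varprojlim\cQ_n^\bullet$ is the prismatic complex of $\mathscr S_K\otimes\cO_{\mathbb C_p}$ modulo $p$, and its Frobenius is $\varphi$.

By \cite[Theorem 9.1]{BS}, the fiber of $\varphi-1$ on this complex, after inverting $\xi$, is the complex of nearby cycles of $\F_p$. This is a canonical isomorphism of complexes of \'etale sheaves. So it respects $W_E$, as well as pullbacks and traces along finite \'etale maps. By properness, the prismatic cohomology groups modulo $p$ become finite dimensional over the algebraically closed field $\cO^\flat[1/\xi]$. Hence $\varphi-1$ is surjective on them, and the formula follows.
\end{proof}

\subsection{Exhaustion by vector bundles.}

Give the $t$-th Witt component of each $x_0(f)$ and $D_i(f)$ the weight $p^t$. For an integer $\ell\ge1$ and a finite dimensional $k$-subspace $U\subseteq A_n$, let
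\[
Q_{\ell,U}(R)\subseteq Q^q_n(R)
\]
be the $R$-span of the products of an element of $U$ with a monomial of weight at most $\ell$ in these components. The definition uses no coordinates, and these submodules exhaust $Q^q_n(R)$.

\begin{lem}\label{exhaust}
The modules $Q_{\ell,U}(R)$ define local sheaves $\cQ_{\ell,U}$, which are vector bundles. Each structure map, and each element of $W_E$, carries $\cQ_{\ell,U}$ into some $\cQ_{\ell',U'}$.
\end{lem}
\begin{proof}
Let $R$ be a chart and $T=Q^q_n(R)$. Only the first $\ell$ Witt components matter, so we work in $W_\ell(T)$. By \eqref{nil} and Lemma \ref{power}, there is $e$, depending only on $\ell$ and $n$, such that
\[
x_0(f^{p^e})=[\bar f]^{p^e},\qquad D_i(f^{p^e})=0\qquad(f\in R).
\]
Here $[\bar f]$ is the Teichm\"uller lift of the image of $f$ in $T$. Let $R'\subseteq R$ be the $W$-subalgebra generated by the $p^e$-th powers. Then $x_0(R')$ lies in the image of $W_\ell(R/p)$, and the $D_i$ are $R'$-linear.

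The finitely many monomials $t^\beta$ with exponents less than $p^e$ generate $R/p^\ell$ over $R'$. So each $x_0(f)$ is a $W_\ell(R/p)$-linear combination of the $x_0(t^\beta)$, and similarly for $D_i(f)$. The polynomials for Witt addition and scalar multiplication preserve weights. Hence $Q_{\ell,U}(R)$ is already spanned by the monomials in the components of the $x_0(t^\beta)$ and $D_i(t^\beta)$. With Lemma \ref{bc}, this shows that it is a finite module, equal to $Q_{\ell,U}(R_0)\otimes_{R_0}R$. We thus obtain compatible equivariant coherent sheaves on $X_K$ and on $\M\otimes k$.

The coherent sheaf on affine space is equivariant under translations by $W^d$, and these act transitively on the closed points of $\mathbb A^d_k$. So it is locally free. The same argument applies to the quotients $\cQ_{\ell',U'}/\cQ_{\ell,U}$. In particular, $Q^q_n(R)/Q_{\ell,U}(R)$ is flat over $R/p$.

It remains to check the condition on open subgroups. Let $D\subseteq\M\otimes k$ be a quasi-compact closed subscheme. Let $R$ be a chart of the completion of $\M$ along $D$, and let $\mathfrak d\subseteq R$ be the ideal of $D$. Put $\overline T=Q^q_n(R)/\mathfrak d$. By \eqref{nil}, the universal maps $R\to W_\ell(\overline T)[\epsilon]$ kill $\mathfrak d^r$ for some $r$. By Lemma \ref{smooth}, an open subgroup of $J$ acts trivially on $R/\mathfrak d^r$. It therefore fixes the image of $Q_{\ell,U}(R)$ in $\overline T$. By the flatness above, this image is $Q_{\ell,U}(R)/\mathfrak d$.

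For the last assertion, note that $Q_{\ell,U}(R)$ is generated over the $p^a$-th powers of $R/p$ by a fixed finite subset of $Q_{\ell,U}(R_0)$. By \eqref{semi}, it suffices to choose $(\ell',U')$ to contain the image of this subset. An element of $W_E$ moves $U$ and multiplies the $D_i$ by a unit of $A$, which only requires enlarging $U$.
\end{proof}

\section{Proof of the main theorems: The sufficiency part}

\subsection{Overview of the proof}

We assume \eqref{iso}. Step 1 proves Theorem \ref{A} with one sufficiently positive Hasse resolution. Theorem \ref{B} involves infinitely many bundles, and maps between them which are not $\cO$-linear. In Step 2 we pass to a limit of resolutions which accommodates both. The functors $\mathbb S^i$ are defined in Step 3.

\subsection{Step 1: Coherent cohomology.}

\begin{proof}[Proof of Theorem \ref{A}]
In \eqref{res}, choose $a_0,a_1,\dots,a_{d-1}$ in turn so large that each sheaf $\cE^j=\cV\otimes\cR^j$ has no higher cohomology at any level $K$. This is possible by Lemma \ref{vanish}; the last sheaf $\cE^d$ has finite support. Then
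\[
R\Gamma(S_K,\cV)\simeq\big[H^0(S_K,\cE^0)\to\cdots\to H^0(S_K,\cE^d)\big].
\]
Put $C_d=Y_d$. By descending induction on $j$, Proposition \ref{lef} gives thickenings $C_j$ of codimension $d-1$ such that
\[
C_{j+1}\subseteq C_j\subseteq Y_j,\qquad H^0(S_K,\cE^j)=H^0(C_{j,K},\cE^j)\quad\text{for all }K.
\]
Since $C_{j+1}\subseteq C_j$, the differentials induce a complex of local sheaves $\cE^j|_{C_j}$. Define
\[
\Pi_j=\Pi(\cE^j|_{C_j}).
\]
By Proposition \ref{rep}, these representations form a complex, they are finitely presented, and
\[
H^0(S_K,\cE^\bullet)=\Hom_J\big(\Pi_\bullet,\cA(K,\Lambda)\big).
\]
All the maps used commute with the Hecke operators. The Shimura datum enters the construction only through lower bounds for the exponents in Construction \ref{cut}. For finitely many data, we take the largest bound at each stage.
\end{proof}

\subsection{Step 2: Passage to the Cousin complex.}

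From now on $\Lambda=k$. Construction \ref{cut} can then be carried out on the stack $\cZ$. We fix one Hasse resolution $\cR^\bullet$ obtained in this way, so that it does not depend on the Shimura datum.

Zariski locally, we trivialize $\omega$ and lift the $s_j$ to functions. Then $\cR^j=\cO/(s_0,\dots,s_{j-1})$ and $F^*\cR^j=\cO/(s_0^p,\dots,s_{j-1}^p)$. Multiplication by $(s_0\cdots s_j)^{p-1}$ defines a map $\cR^j\to F^*\cR^j$. It does not depend on the lifts, because
\[
(s_0\cdots s_{i-1})^{p-1}\cdot(s_0,\dots,s_{i-1})\subseteq(s_0^p,\dots,s_{i-1}^p)\qquad(i\le j).
\]
These maps commute with the differentials. Since $F$ is flat, we obtain a local morphism $\cR^\bullet\to F^*\cR^\bullet$ of resolutions of $\cO$. For a filtered union $\cQ$ of vector bundles, put
\[
\cK^\bullet(\cQ)=\varinjlim_t\ \cQ\otimes F^{t*}\cR^\bullet.
\]

\begin{lem}\label{cousin}
The complex $\cK^\bullet(\cQ)$ is a resolution of $\cQ$ by sheaves without higher cohomology on $X_K$. An additive map $\alpha:\cQ\to\cQ'$ satisfying \eqref{semi} induces a map $\cK^\bullet(\cQ)\to\cK^\bullet(\cQ')$. This map depends only on $\alpha$ and $b-a$, and the construction is compatible with composition.
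\end{lem}
\begin{proof}
The complex is a filtered colimit of resolutions. For the vanishing we may assume that $\cQ$ is a vector bundle and that $j<d$. The transition map from stage $t$ to stage $t'$ factors through multiplication by the $(p^{t'-t}-1)$-th power of $F^{t*}s_j$. This is a section of an ample line bundle on the fixed scheme $(F^t)^{-1}(Y_j)$. By Serre vanishing, the transition map kills higher cohomology when $t'$ is large.

A map satisfying \eqref{semi} is an $\cO$-linear map $F^a_*\cQ\to F^b_*\cQ'$. Tensoring it with $F^{t*}\cR^\bullet$ and using the projection formula, we get
\begin{equation}\label{induced}
\cQ\otimes F^{(t+a)*}\cR^\bullet\longrightarrow\cQ'\otimes F^{(t+b)*}\cR^\bullet.
\end{equation}
These maps commute with the transition maps. Zariski locally they are just the maps induced by $\alpha$ on quotients, which gives the remaining assertions.
\end{proof}

\subsection{Step 3: \'Etale cohomology.}

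\begin{proof}[Proof of Theorem \ref{B}]
For a local sheaf $\cE$ and a smooth representation $\pi$ of $J$ over $\F_p$, put
\[
\Phi(\cE,\pi)=\Hom_J\big(\Pi(\cE),\pi\otimes k\big)=\Big(\varprojlim_D\ \pi\otimes_{\F_p}H^0(D,\cE|_D)\Big)^J.
\]
The second expression uses only the additive structure of the spaces of sections. A $J$-equivariant map satisfying \eqref{semi} sends sections over $(F^a)^{-1}(D)$ to sections over $(F^b)^{-1}(D)$, so it acts on $\Phi(-,\pi)$. The Weil descent datum commutes with $J$, so it acts as well.

Suppose that $\cE$ is the restriction of a local vector bundle to a thickening. Then \eqref{formal} and Proposition \ref{rep}(1) give
\begin{equation}\label{key}
H^0(X_K,\cE)=\Phi\big(\cE,\cA(K,\F_p)\big).
\end{equation}
By \eqref{pair}, this sends $f$ to the function $(g_p,g)\mapsto g_p^{-1}f(g)$. It therefore commutes with the additive maps just described, and with the Hecke operators.

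Now define
\[
\mathbb K_n^{q,j}(\pi)=\varinjlim_{\ell,U,t}\ \Phi\big(\cQ_{\ell,U}\otimes F^{t*}\cR^j,\ \pi\big),\qquad\text{where }\cQ_{\ell,U}\subseteq\cQ_n^q.
\]
By Lemma \ref{exhaust} and \eqref{induced}, the structure maps and $W_E$ act on these groups. We obtain an inverse system, indexed by $n$, of double complexes of $\cO^\flat$-modules with commuting semilinear actions of $\varphi$ and $W_E$. Let $\mathbb K_n(\pi)$ be the total complex, and set
\[
\mathbb S^i(\pi)=\Big(H^i\big(R\varprojlim_n\mathbb K_n(\pi)\big)[1/\xi]\Big)^{\varphi=1}.
\]
This is an additive functor of $\pi$, and its definition involves only the local datum.

Take $\pi=\cA(K,\F_p)$. Each $(F^t)^{-1}(Y_j)$ is a thickening, so \eqref{key} applies to every term of the colimit. Global sections on $X_K$ commute with filtered colimits, and hence
\[
\mathbb K_n^{q,j}(\pi)=H^0\big(X_K,\cK^j(\cQ_n^q)\big).
\]
Lemma \ref{cousin} then gives $\mathbb K_n(\pi)\simeq R\Gamma(X_K,\cQ_n^\bullet)$, compatibly with the structure maps, $W_E$ and the Hecke operators. The theorem follows from Proposition \ref{prism}.
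\end{proof}

\end{document}
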